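\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\KE}{ds^2_{\rm KE}}
\newcommand{\Be}{ds^2_{\rm B}}
\newcommand{\Ko}{ds^2_{\rm Kob}}

\title[Boundary growth of K\"ahler-Einstein metrics]{Boundary growth of K\"ahler-Einstein metrics on weakly pseudoconvex domains}
\author{Claude}
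\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the order of growth of the complete K\"ahler-Einstein volume form at finite type boundary points modelled on Kohn's special domains $\re w+\sum|f_j(z)|^2<0$. It is a power of the boundary distance times a power of its logarithm, and both exponents can be read off from a dlt model of the ideal $(f_j)$. The growth differs from that of the Bergman kernel unless a single divisor computes the log canonical threshold. As an application, we show that on a real analytic pseudoconvex domain in $\C^3$ the K\"ahler-Einstein metric is not comparable, in either direction, with the Bergman metric or with the Kobayashi metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain. By the theorems of Cheng-Yau and Mok-Yau \cite{CY,MY}, $\Omega$ carries a unique complete K\"ahler-Einstein metric with Einstein constant $-1$. It has the form
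$$\KE=\sum u_{j\bar k}\,dz_j\,d\bar z_k,\qquad \det(u_{j\bar k})=e^u,$$
and so it is determined by its volume density $V_\Omega=e^u$. We study the growth of $V_\Omega$ at weakly pseudoconvex boundary points. Throughout, $\delta$ is the distance to $\partial\Omega$, and $K_\Omega$ is the Bergman kernel on the diagonal.

If $\Omega$ is strongly pseudoconvex, then $V_\Omega\asymp\delta^{-n-1}$, and a full expansion is known \cite{Fef,CY,LM}. On domains with the uniform squeezing property, such as convex domains, $V_\Omega\asymp K_\Omega$ and the K\"ahler-Einstein, Bergman and Kobayashi metrics are equivalent (cf. \cite{LSY,Yeung}). Finer information is available for some domains with large symmetry groups \cite{Bla,Gon}. Beyond cases of this kind, the boundary behaviour of the metric and of its volume at weakly pseudoconvex points has remained open (cf. \cite{Gon}).

A related problem, which goes back to Yau, asks when the K\"ahler-Einstein and Bergman metrics are equivalent (cf. \cite{LSY,YW,WY}). It was recently proved that, among smoothly bounded pseudoconvex domains, they coincide only on those biholomorphic to the ball \cite{HHLS}. The Bergman and Kobayashi metrics of such a domain need not be equivalent \cite{DFH}. This does not decide whether the K\"ahler-Einstein and Bergman metrics always are, and we know of no earlier answer to that question.

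The Bergman kernel is much better understood. Herbort \cite{Her} found that a logarithm can occur in its growth at a point of finite type, and Kamimoto \cite{Kam} explained this by Newton polyhedra. Chen and Lee \cite{CL} computed the growth on all of the special domains $\re w+|f(z)|^2<0$ of Kohn \cite{Kohn}, where $f=(f_1,\dots,f_m)$ is holomorphic. The answer involves the log canonical threshold $c$ of the ideal $(f_1,\dots,f_m)$, and the dimension $d$ of the dual complex of the divisors that compute $c$.

We solve the corresponding problem for the K\"ahler-Einstein metric. A third invariant appears. It is an integer $b$, defined in Section 2.2, with $d\leq b\leq n-1$. The next statement is the principal case of Theorem \ref{main}.

\begin{theorem}\label{intro}
Let $f:(\C^n,0)\to(\C^m,0)$, $n\geq2$, be a holomorphic germ with an isolated zero. Let $\Omega\subset\C^{n+1}$ be a bounded pseudoconvex domain given near $0$ by $\re w+Q(z,w)<0$, where $Q$ is smooth and
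$$C^{-1}|f(z)|^2\leq Q(z,w)\leq C(|f(z)|^2+|w|^2).$$
Then, as $0$ is approached within any nontangential cone,
$$V_\Omega\asymp\frac{1}{\delta^{2+c}\,|\log\delta|^{d+b}},\qquad K_\Omega\asymp\frac{1}{\delta^{2+c}\,|\log\delta|^{d}}.$$
The two orders agree if and only if exactly one divisor computes $c$.
\end{theorem}

The new statement is the estimate for $V_\Omega$. The one for $K_\Omega$ is essentially that of \cite{CL}, and is included for comparison. For monomial ideals $b=d$, but in general $b$ is not determined by $c$ and $d$. When $b>0$, the metric collapses at the boundary point (Corollary \ref{collapse}). As an application, we answer the above equivalence question negatively, in both directions (Theorem \ref{main2}). Our hypotheses are not claimed to hold at every point of finite type, and the growth at an arbitrary such point is left open.

The upper bound for $V_\Omega$ comes from a barrier built out of the rescaled logarithms of the equations of the exceptional divisors. These are the coordinates in which Zhang \cite{Zh} described collapsing K\"ahler-Einstein metrics along toroidal degenerations, and the barrier is modelled on the background potential of \cite{Ruan,Zh}. The lower bound uses Ko\l odziej's method \cite{Kolo}. Uniform versions of that method for degenerating compact manifolds are in \cite{DGG,Li}, and bounds for K\"ahler-Einstein potentials near log canonical singularities are in \cite{DGG,DFS}. What we need is a volume-capacity inequality on shrinking domains with the exact power of the logarithm. We derive it from a reverse H\"older inequality for log-concave measures.

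Section 2 defines the invariants and states the main results. In Section 3 we prove Theorem \ref{main}: the upper bound is in Section 3.2, and the lower bound is in Sections 3.3 and 3.4. Section 4 contains the proof of Theorem \ref{main2}.

\section{Main Theorems}

We write $\lambda$ for Lebesgue measure, and $|\Sigma|=\lambda(\Sigma)$. The symbols $\lesssim$ and $\asymp$ denote estimates whose constants are independent of the small parameter, which is $\delta$ or $\tau$. We abbreviate plurisubharmonic to psh.

\subsection{K\"ahler-Einstein volume form}

For a locally bounded psh function $v$, let $\MA(v)$ be its Monge-Amp\`ere measure \cite{BT}, normalized to equal $\det(v_{j\bar k})\lambda$ when $v$ is smooth. We call $v$ a \emph{subsolution} if $\MA(v)\geq e^v\lambda$. The maximum of two subsolutions is a subsolution.

\begin{proposition}[\cite{CY,MY}]\label{basic}
Let $\Omega$ and $\Omega'$ be bounded pseudoconvex domains.
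\begin{itemize}
\item[i)] If $v$ is a subsolution on $\Omega$, then $e^v\leq V_\Omega$.
\item[ii)] If the dimensions are equal and $\Phi:\Omega'\to\Omega$ is holomorphic, then $|\det\Phi'|^2\,V_\Omega\circ\Phi\leq V_{\Omega'}$.
\item[iii)] $V_{\Omega\times\Omega'}=V_\Omega V_{\Omega'}$.
\end{itemize}
\end{proposition}

Here i) follows from the comparison principle, because $\log V_\Omega$ is the decreasing limit of the solutions on strongly pseudoconvex subdomains, and these blow up at the boundary. Part ii) is the Schwarz lemma for volume forms, and iii) follows from uniqueness.

\subsection{Models of an ideal}

Let $\fa=(f_1,\dots,f_m)$ be an ideal of germs at $0\in\C^n$, $n\geq2$, with zero set $\{0\}$. It contains a power of the maximal ideal, so we may take the $f_j$ to be polynomials with no other common zero. A change of generators multiplies $|f|$ by a bounded factor near $0$, and affects none of our statements.

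For a prime divisor $F$ over $\C^n$ with centre $0$, put
$$N(F)=\ord_F\fa,\qquad A(F)=1+\ord_F(dz_1\wedge\dots\wedge dz_n).$$
The log canonical threshold is $c=\min_FA(F)/N(F)$. We call $F$ \emph{critical} if $A(F)=cN(F)$.

Let $\pi:X\to\C^n$ be a projective birational morphism that is an isomorphism over $\C^n\setminus\{0\}$. Suppose that $X$ is normal and $\mathbb Q$-factorial, and that $E=\pi^{-1}(0)$ is a union of critical divisors $E_i$. A \emph{stratum} is an irreducible component of an intersection of some of the $E_i$. Put $H=-\sum N(E_i)E_i$, so that the elements of $\fa$ are sections of $\cO_X(H)$. We call $X$ a \emph{model} of $\fa$ if the following hold.
\begin{itemize}
\item[(M1)] At a general point of each stratum, $X$ is smooth, $E$ has simple normal crossings, and $\fa\cdot\cO_X=\cO_X(H)$.
\item[(M2)] The centre on $X$ of every critical divisor is a stratum. The intersection of two strata is a union of strata. All minimal strata have the same dimension.
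\item[(M3)] For some integer $q>0$, all $qE_i$ are Cartier, and $\cO_X(qH)$ is generated by finitely many global sections $g_a$.
\end{itemize}

\begin{lemma}\label{model}
Every such ideal has a model.
\end{lemma}

\begin{proof}
Take the divisors $D_1,\dots,D_k$ of $k>c$ general linear combinations of the $f_j$, and put $\Delta=\frac ck\sum D_j$. Apply Bertini's theorem on a log resolution of $\fa$. It shows that $(\C^n,\Delta)$ is log canonical, that its log canonical places are the critical divisors, and that $\ord_FD_j=N(F)$ for each critical $F$.

Let $X_1$ be a $\mathbb Q$-factorial dlt modification of this pair \cite[1.34, 1.36]{Kol}, and let $\Delta_1$ be the strict transform of $\Delta$. Then $K_{X_1}+E+\Delta_1\sim_{\mathbb Q}0$ and $\Delta_1\sim_{\mathbb Q}cH$. For small rational $\varepsilon>0$, the pair $(X_1,E+(1+\varepsilon)\Delta_1)$ is dlt and the pair $(X_1,E+\Delta_1+\varepsilon cH)$ is klt. Both have log canonical divisor $\sim_{\mathbb Q}\varepsilon cH$.

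By \cite{BCHM}, a minimal model program with scaling for the klt pair over $\C^n$ terminates with some $X$. By the base point free theorem, $H$ is semiample on $X$, which gives (M3). The same steps form a program for the dlt pair. Hence $(X,E+\Delta_X)$ is dlt, and it is crepant over $(\C^n,\Delta)$. In particular $X\neq\C^n$. Since $\C^n$ is smooth, the exceptional locus is divisorial, and so it is $E=\pi^{-1}(0)$.

The log canonical centres of $(X,E+\Delta_X)$ are the strata, and $\Delta_X$ contains none of them \cite[4.16]{Kol}. Thus the equation of $D_1$ generates $\cO_X(H)$ at their general points, and (M1) follows. The rest of (M2) is \cite[4.40, 4.41]{Kol}.
\end{proof}

Fix a model. Define $d$ by requiring that the minimal strata have dimension $n-1-d$. Let $\nu$ be the least dimension of the image of a stratum under the morphism $[g]$ to projective space given by the $g_a$. Equivalently, $\nu$ is the least Iitaka dimension of the restriction of $H$ to a stratum. Put
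$$b=n-1-\nu.$$
Then $d\leq b\leq n-1$. If $d=0$, the connected set $E$ is irreducible, and it is the only critical divisor. In that case $-E$ is relatively ample, so $b=0$. If $d>0$, there are several critical divisors and $b>0$.

Fix a small ball $B$ centred at $0$. For small $\tau>0$ put
$$S_\tau=\{z\in B:|f(z)|^2<\tau\},\qquad L=|\log\tau|,\qquad\Lambda=\tau^{-c}L^{-d-b}.$$

\begin{theorem}\label{main}
With this notation, the following hold.
\begin{itemize}
\item[i)] $V_{S_\tau}(0)\asymp\tau^{-c}L^{-d-b}$ and $K_{S_\tau}(0)\asymp|S_\tau|^{-1}\asymp\tau^{-c}L^{-d}$.
\item[ii)] Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain with $0\in\partial\Omega$, and with a $C^1$ defining function $r$ on $B$. Suppose that there are constants $s,C>0$ with these properties.
\begin{itemize}
\item[(A)] $C^{-1}|r(z)|\leq|f(z)|^{2s}\leq C|z|$ on $B$.
\item[(B)] For every small $\tau$, there is a continuous psh function $\chi_\tau$ on $\Omega\cap B$ such that $\chi_\tau\leq C-\log(1+|f|^2/\tau)$ everywhere, and $\chi_\tau\geq-C$ on $\Omega\cap S_{9\tau}$.
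\end{itemize}
Then, as $0$ is approached within any nontangential cone,
$$V_\Omega\asymp\delta^{-c/s}|\log\delta|^{-d-b},\qquad K_\Omega\asymp\delta^{-c/s}|\log\delta|^{-d}.$$
\end{itemize}
\end{theorem}

By i), the numbers $d$ and $b$ do not depend on the model.

\begin{proof}[Proof of Theorem \ref{intro}]
Apply ii) in $\C^{n+1}$ to $\tilde f=(w,f_1^2,\dots,f_m^2)$, with $s=\frac12$. Since $|\tilde f|\asymp|w|+|f|^2$, condition (A) holds. On $\Omega\cap B$ we have $\re w<0$ and $|f|^2\lesssim|w|$. So (B) holds with $\chi_\tau=-2\log|1-w/\sqrt\tau|$.

The set $\{|\tilde f|<t\}$ lies between two products $\{|w|<C^{\pm1}t\}\times S_{C^{\pm1}t}$. By i) and Proposition \ref{basic}, the invariants of $\tilde f$ are therefore $\tilde c=1+c/2$, $\tilde d=d$ and $\tilde b=b$. The last assertion of the theorem was explained after the definition of $b$.
\end{proof}

\begin{corollary}\label{collapse}
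In the situation of Theorem \ref{main} ii), the K\"ahler-Einstein ball of radius $1$ about the approaching point $z$ has volume $\lesssim|\log\delta|^{-b}$.
\end{corollary}

\begin{proof}
Let $\Phi$ be holomorphic with $\|\Phi\|_{L^2}=1$ and $|\Phi(z)|^2=K_\Omega(z)$. The function $h=|\Phi|^2/V_\Omega$ satisfies $\Delta h\geq-Ch$ for the K\"ahler-Einstein Laplacian, and its integral is a dimensional constant. The mean value inequality under a lower Ricci bound (cf. \cite{PLi}) bounds the volume of the ball by $C/h(z)=CV_\Omega(z)/K_\Omega(z)$.
\end{proof}

\begin{example}\label{cone}
Let $G$ be a form of degree $n$ that defines a smooth hypersurface $Z\subset\mathbb P^{n-1}$, and let $f=(G,z_1^{n+1},\dots,z_n^{n+1})$. Blow up $0$, and then blow up $Z$ inside the exceptional divisor. The exceptional divisors $E_1$ and $E_2$ have $A=N=n$ and $A=N=n+1$ respectively, and $\fa$ becomes invertible. This is a model with $q=1$ and $g=f$. On $E_1\cap E_2$ the map $[f]$ is constant, equal to $[1:0:\dots:0]$. Hence $c=d=1$ and $b=n-1$. Theorem \ref{intro} gives
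$$V_\Omega\asymp\delta^{-3}|\log\delta|^{-n},\qquad K_\Omega\asymp\delta^{-3}|\log\delta|^{-1}.$$
\end{example}

\begin{example}
Let $\fa$ be monomial. The point $c^{-1}(1,\dots,1)$ lies in the relative interior of a compact face $\Gamma$ of the Newton polyhedron. If $\Gamma$ has codimension $\ell$, then $|S_\tau|\asymp\tau^cL^{\ell-1}$, so $d=\ell-1$.

Every critical divisor $F$ is toric, and its weight attains its minimum over the polyhedron on all of $\Gamma$. So the monomials at the vertices of $\Gamma$ generate $\cO_X(H)$ at the general point of the centre of $F$. Their ratios, restricted to $F$, generate a field of transcendence degree $n-\ell$. Every stratum is such a centre, so $\nu\geq n-\ell$. Thus $b=d=\ell-1$.
\end{example}

\begin{example}
A holomorphic support function is not needed. Let $r=\re w+P(z)$, where $P$ is smooth, $|P|\lesssim|f|^2$, and $P-\varepsilon|f|^2$ is psh for some $\varepsilon>0$. This allows polynomials of Kohn-Nirenberg type. The function
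$$\kappa(w)=\log\frac{|\sinh w|^2+|\sinh\sqrt2w|^2}{|w|^2}$$
is continuous and subharmonic, and $\kappa\leq C+3|\re w|-\log(1+|w|^2)$. On $\Omega\cap B$ we have $\varepsilon|f|^2-r\gtrsim|\re w|+|f|^2$. Hence, for large $C_1$, condition (B) holds for $\tilde f$ with $\chi_\tau=\kappa(w/\sqrt\tau)+C_1(r-\varepsilon|f|^2)/\sqrt\tau$. The conclusion of Theorem \ref{intro} therefore holds for these domains too.
\end{example}

\subsection{Comparison of invariant metrics}

Let $\Be$ and $\Ko$ denote the squared length functions of the Bergman and Kobayashi metrics. We use the bounded form of Herbort's domain \cite{Her}, which is pseudoconvex and has smooth real analytic boundary.

\begin{theorem}\label{main2}
On the domain
$$\Omega=\{(z_1,z_2,w)\in\C^3:\ |w|^2+|z_1|^6+|z_1z_2|^2+|z_2|^6<1\},$$
each of the four ratios
$$\frac{\KE}{\Be},\qquad\frac{\Be}{\KE},\qquad\frac{\KE}{\Ko},\qquad\frac{\Ko}{\KE}$$
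is unbounded on the set of nonzero tangent vectors.
\end{theorem}

\section{Proof of Theorem \ref{main}}

\subsection{Sublevel sets}

The sections $g_a$ are polynomials on $\C^n$ whose only common zero is $0$. Put
$$\varphi=\log|f|^2,\qquad\psi=\tfrac1q\log\sum|g_a|^2,\qquad T_\tau=\{z\in B:e^\psi<\tau\}.$$
Each $f_j^q$ is a section of $\cO_X(qH)$. After rescaling the $g_a$, we therefore have $\varphi\leq\psi$ on $B$, and $T_\tau\subset S_\tau$. For small $\tau$ both sets are hyperconvex and relatively compact in $B$. They are connected, since the real polynomials $|f|^2$ and $|g|^2$ have no small positive critical values.

Let $\varpi:Y\to\C^n$ be a projective log resolution of $\fa$ that factors through $X$ and is an isomorphism over $\C^n\setminus\{0\}$. Cover $\varpi^{-1}(0)$ by finitely many unit polydiscs. We require that their coordinates $y$ extend past radius $2$, and that $\varpi^{-1}(0)$ is a union of coordinate hyperplanes in each. We call the indices of these hyperplanes \emph{exceptional}. Writing $y_j=\exp(-x_j/2+\ii\vartheta_j)$, we have in each chart
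\begin{equation}\label{chart}
e^\varphi\asymp e^{-\langle N,x\rangle},\qquad e^\psi\asymp e^{-\langle M,x\rangle},\qquad\varpi^*\lambda\asymp e^{-\langle A,x\rangle}dx\,d\vartheta.
\end{equation}
Here $0<M_j\leq N_j\leq A_j/c$ if $j$ is exceptional, and $(M_j,N_j,A_j)=(0,0,1)$ otherwise.

In a given chart, let $I=\{j:A_j=cN_j\}$. By (M1) and (M2), $M_i=N_i$ for $i\in I$. Suppose that $I\neq\emptyset$, and let $W=\{y_i=0,\ i\in I\}$. Then $W$ is open in the centre of a critical divisor, and that centre maps onto a stratum of $X$. Consequently
\begin{equation}\label{rank}
|I|\leq d+1,\quad\text{and $[g]$ has generic rank at least $\nu$ on $W$.}
\end{equation}
By (M1), a chart on $X$ itself at a general point of a minimal stratum also satisfies \eqref{chart}, with exactly $d+1$ exceptional indices, all in $I$. We call it a \emph{central chart}.

We use an elementary estimate. Suppose that $\alpha_j>0$, $\beta_j\geq0$ and $\alpha_j\geq c\beta_j$, with equality exactly for $j\in I$. Then
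\begin{equation}\label{laplace}
\int_{\{x\in\R^n_+:\,\langle\beta,x\rangle\geq L\}}e^{-\langle\alpha,x\rangle}dx\ \asymp\ \tau^cL^{|I|-1}\qquad\text{if }I\neq\emptyset,
\end{equation}
as one sees by integrating first in the variables $x_i$, $i\in I$. If $I=\emptyset$, the integral is $O(\tau^{c+\kappa})$ for some $\kappa>0$.

\begin{lemma}\label{volume}
There is $\eta\in(0,1)$ such that
$$|T_\tau|\asymp|S_\tau|\asymp\int_{S_\tau}e^{\eta(\psi-\varphi)}d\lambda\asymp\tau^cL^d.$$
Moreover $K_{S_\tau}(0)\asymp\tau^{-c}L^{-d}$.
\end{lemma}

\begin{proof}
The first three quantities are in increasing order. To bound the third from above, use \eqref{rank} and \eqref{laplace} with $\alpha=A-\eta(N-M)$ and $\beta=N$, for small $\eta$. A central chart gives $|T_\tau|\gtrsim\tau^cL^d$.

Constant functions give $K_{S_\tau}(0)\geq|S_\tau|^{-1}$. In a central chart, the preimage of $S_\tau$ contains the complete Reinhardt set $\{|y_j|<1,\ |y^N|^2<\tau/C\}$, whose centre maps to $0$. Averaging over tori gives $\tau^cL^d|\Phi(0)|^2\lesssim\int_{S_\tau}|\Phi|^2d\lambda$ for every holomorphic $\Phi$.
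\end{proof}

\subsection{Upper bound}

\begin{proposition}\label{upper}
$V_{S_{3\tau}}(0)\lesssim\Lambda$.
\end{proposition}

\begin{proof}
Choose a minimal stratum $Z$ whose image under $[g]$ has dimension $\nu$. In this proof $I=\{i:Z\subset E_i\}$, $N_i=N(E_i)$ and $A_i=A(E_i)$. By (M2), $Z$ has a relatively compact neighbourhood $\mathcal N$ in $X$ whose closure meets no $E_j$ with $j\notin I$, and meets $\bigcap_IE_i$ only in $Z$.

Cover $Z$ by finitely many small open sets. On each of them, $X$ is embedded in an affine space with coordinates $\zeta_k$, the divisor $qE_i$ has an equation $h_i$, and one of the $g_a$, say $g_0$, generates $\cO_X(qH)$. A function is called smooth if it extends smoothly in these embeddings. Using a Hermitian metric on $\cO_X(qE_i)$, choose a global function $t_i$ that is locally $-\frac1q\log|h_i|^2$ plus a smooth function. Then $\psi+\sum_IN_it_i$ is smooth on $\mathcal N$.

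Put $\varepsilon=(2\sum_IN_i)^{-1}$ and
$$\xi_0=1-(\psi+L)^2,\qquad\xi_i=\frac{t_i}L-\varepsilon\quad(i\in I).$$
Let $\mathcal R\subset\mathcal N\setminus E$ be the set where all of these functions are positive. They are uniformly bounded on $\mathcal R$. For small $\tau$, the closure of $\mathcal R$ is compact in $\mathcal N\setminus E$ and lies close to $Z$. We regard it as a subset of $S_{3\tau}$. With $\omega_X$ the restriction of a K\"ahler form under a projective embedding, define
$$\theta=\frac{\sum\ii dg_a\wedge d\bar g_a}{|g|^2}+\frac{\omega_X}{L}+\frac{1}{L^2}\sum_{i\in I}\ii\partial t_i\wedge\bar\partial t_i.$$

We claim that
\begin{equation}\label{thetan}
\theta^n\lesssim\Lambda\,\lambda\qquad\text{on }\mathcal R.
\end{equation}
On one of the open sets above, the Cauchy-Binet formula bounds $\theta^n$ by a constant times a finite sum of terms $L^{-n_2-2n_3}|J|^2\lambda$. Here $J\,dz_1\wedge\dots\wedge dz_n$ is a wedge product of $n_1$ forms $dg_a/g_0$, of $n_2$ forms $d\zeta_k$, and of $n_3$ forms $dh_i/h_i$, with $n_1+n_2+n_3=n$.

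All of these forms are logarithmic at the general point of $E_i$, so $\ord_{E_i}J\geq-A_i$. By normality, $\hat J=J^q\prod h_i^{A_i}$ is holomorphic. Since $A_i=cN_i$, we have $\prod|h_i|^{2A_i/q}\asymp e^{c\psi}$. Hence
$$|J|^2\asymp\tau^{-c}|\hat J|^{2/q}\qquad\text{on }\mathcal R.$$

At a general point of $Z$, the function $\hat J$ is a unit times the $q$-th power of the coefficient of our wedge product in a logarithmic frame. Consider the fibre of the logarithmic cotangent bundle at that point. Since
$$dg_a/g_0=d(g_a/g_0)+(g_a/g_0)\,dg_0/g_0,$$
the forms $dg_a/g_0$ span a subspace of dimension at most $\nu+1$. Together with the $d\zeta_k$, they span a subspace of dimension at most $\dim Z+1=n-d$.

Thus, if $n_1>\nu+1$ or $n_1+n_2>n-d$, then $\hat J$ vanishes on $Z$. By the Nullstellensatz, $|\hat J|$ is then bounded by a positive power of $\max|h_i|$. On $\mathcal R$ this is $O(\tau^\kappa)$ for some $\kappa>0$, and such terms are negligible. For all other terms,
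$$n_2+2n_3=(n-n_1)+(n-n_1-n_2)\geq b+d.$$
This proves \eqref{thetan}.

Let $u=\log V_{S_{3\tau}}$ and $\xi=\xi_0\prod_I\xi_i$. For each factor $\xi_j$, the forms $\ii\partial\xi_j\wedge\bar\partial\xi_j$ and $-\ddb\xi_j$ are at most $C\theta$ on $\mathcal R$. The function $e^u\xi^{2n}$ vanishes on $\partial\mathcal R$. At its maximum point,
$$0<\ddb u\leq-2n\,\ddb\log\xi\lesssim\xi^{-2}\theta.$$
The equation for $u$ and \eqref{thetan} now give $e^u\xi^{2n}\lesssim\Lambda$ at that point, and hence on all of $\mathcal R$.

Finally, in a central chart of $Z$, take the disc on which $y_i=\zeta$ for $i\in I$ and the other coordinates vanish. Choose its radius so that $\psi=-L+o(1)$ on its boundary. Then the disc maps into $S_{3\tau}$, with its centre going to $0$. On its boundary $t_i/L\to2\varepsilon$, so the boundary lies in $\mathcal R$ and $\xi\gtrsim1$ there. Since $u$ is subharmonic on the disc, $e^{u(0)}\lesssim\Lambda$.
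\end{proof}

\subsection{Volume and capacity}

In the next lemma we identify $(\C^*)^n$ with $\R^n\times\mathbb T^n$ by the coordinates $(x,\vartheta)$. Its second half is the usual argument for Borell's lemma \cite{Bor}.

\begin{lemma}\label{holder}
Let $P\subset\R^n_+$ be a nonempty closed convex set with $P+\R_+^n\subset P$, and let $A\in\R^n_{>0}$. Let $\mu$ be the probability measure on $P\times\mathbb T^n$ proportional to $e^{-\langle A,x\rangle}dx\,d\vartheta$. Let $u\leq0$ be bounded and psh on $(P+(-1,1)^n)\times\mathbb T^n$. If $p\geq1$ and $\mu(G)\geq\kappa>0$, then
$$\|u\|_{L^p(\mu)}\leq C(n,p,A,\kappa)\int_G|u|\,d\mu.$$
\end{lemma}

\begin{proof}
The function $\hat u(x)=-\max_\vartheta u(x,\vartheta)$ is concave, and $0\leq\hat u\leq|u|$. The negative psh functions on $(-1,1)^n\times\mathbb T^n$ whose maximum on the central torus is $-1$ form a bounded family in $L^p_{\rm loc}$. By translation and homogeneity,
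$$\int_{(x+[-\frac12,0]^n)\times\mathbb T^n}|u|^p\leq C\,\hat u(x)^p\qquad(x\in P).$$
Integrate this over $P$ against $e^{-\langle A,x\rangle}dx$, and use $P+[0,\frac12]^n\subset P$. We get $\|u\|_{L^p(\mu)}\leq C\|\hat u\|_{L^p(\mu)}$.

Put $t_0=2\kappa^{-1}\int_G|u|\,d\mu$, which we may assume to be positive. By Chebyshev's inequality, $\mu(\hat u\geq t_0)\leq1-\kappa/2$. By Pr\'ekopa's theorem, $t\mapsto\mu(\hat u\geq t)$ is log-concave, and it equals $1$ at $t=0$. So $\mu(\hat u\geq tt_0)\leq(1-\kappa/2)^t$ for $t\geq1$. Therefore $\|\hat u\|_{L^p(\mu)}\leq Ct_0$.
\end{proof}

In each chart of Section 3.1 we take
$$P=\{x\in\R^n_+:\langle M,x\rangle\geq L-C_0\}.$$
Here $C_0>0$ is so large that $P\times\mathbb T^n$ contains, up to a null set, the part of $\varpi^{-1}(T_\tau)$ in the unit polydisc. Fix $R\geq3$ such that $(P+(-1,1)^n)\times\mathbb T^n$ maps into $T_{R\tau}$ for all charts and all small $\tau$. For a Borel set $\Sigma\subset T_{R\tau}$, let
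$$\Capa(\Sigma)=\sup\Big\{\int_\Sigma\MA(v):\ v\text{ psh on }T_{R\tau},\ -1\leq v\leq0\Big\}.$$

\begin{proposition}\label{cap}
For every $p\geq1$, all small $\tau$, and all Borel sets $\Sigma\subset T_\tau$,
$$|\Sigma|\leq C_p\,\tau^cL^d\,\big(L^b\Capa(\Sigma)\big)^p.$$
\end{proposition}

\begin{proof}
We may assume that $\Sigma$ is compact. Let $u$ be its relative extremal function in $T_{R\tau}$. Thus $u$ is psh, $-1\leq u\leq0$, $u$ tends to $0$ at the boundary, $u=-1$ almost everywhere on $\Sigma$, and $\int\MA(u)=\Capa(\Sigma)$ \cite{BT}. B\l ocki's inequality \cite{Bl1} states that, for every bounded psh function $\rho$ on $T_{R\tau}$,
\begin{equation}\label{blocki}
\int|u|^n\MA(\rho)\leq n!\,(\operatorname{osc}\rho)^n\int\MA(u).
\end{equation}

We first construct $\rho$. Let $F_j$, $j\geq1$, be the components of $\varpi^{-1}(0)$, and let $\ell_j$ be the logarithm of the squared norm of the canonical section of $\cO(F_j)$. There is a relatively ample divisor $-\sum e_jF_j$ with $e_j\geq0$. We can choose the metrics and constants $C',C''$, and then a small $t>0$, so that
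$$\sigma_0=\sum e_j\ell_j+C'|z|^2-C'',\qquad\sigma_j=\sigma_0+t\ell_j\quad(j\geq1)$$
are negative on $\varpi^{-1}(\overline B)$, and so that their Levi forms off $\varpi^{-1}(0)$ extend to K\"ahler forms on that set. These functions descend to psh functions on $B$. Put
$$\rho=\tau^{-q}|g|^2+\sum_{j\geq0}e^{\sigma_j/L}.$$
This function is psh, and bounded on $T_{R\tau}$ uniformly in $\tau$. We have
$$\ddb e^{\sigma/L}=e^{\sigma/L}\big(L^{-1}\ddb\sigma+L^{-2}\ii\partial\sigma\wedge\bar\partial\sigma\big),$$
and $\partial\sigma_j-\partial\sigma_0=t\,\partial\ell_j$. So, on the part of a chart where all $x_j\leq C_1L$ for a fixed $C_1$,
\begin{equation}\label{rho}
\begin{split}
\ddb\rho\gtrsim{}&\tau^{-q}\sum_a\ii dg_a\wedge d\bar g_a+L^{-1}\sum_j\ii dy_j\wedge d\bar y_j\\
&+L^{-2}\sum_{j\text{ exceptional}}\ii\frac{dy_j\wedge d\bar y_j}{|y_j|^2}.
\end{split}
\end{equation}

Now fix a chart, with its set $I$ and its measure $\mu$ on $P\times\mathbb T^n$.

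\emph{Case $I\neq\emptyset$.} By \eqref{rank}, there is a point $y^*\in W$, with $0<|y_j^*|<1$ for $j\notin I$, at which the following holds after renumbering. The section $g_0$ generates the pull-back of $\cO_X(qH)$, and $g_1/g_0,\dots,g_\nu/g_0$ have independent differentials on $W$. Complete them to coordinates on $W$ by the $y_j$ with $j$ in a set $I'$ of $n-|I|-\nu$ indices. Fix $i_0\in I$. Since $dg_0/g_0-q\sum_IM_i\,dy_i/y_i$ is holomorphic near $y^*$, the form
\begin{equation}\label{wedge}
\frac{dg_0}{g_0}\wedge\dots\wedge\frac{dg_\nu}{g_0}\wedge\bigwedge_{j\in I'}dy_j\wedge\bigwedge_{i\in I\setminus\{i_0\}}\frac{dy_i}{y_i}
\end{equation}
is a nonvanishing holomorphic multiple of $\bigwedge_{j=1}^ndy_j/y_j$ near $y^*$.

Let $G$ be the set on which $(y_j)_{j\notin I}$ lies in a small fixed ball about $(y_j^*)_{j\notin I}$, and
$$L\leq\sum_{i\in I}M_ix_i\leq L+1,\qquad x_i\geq\frac{L}{2\sum_IM_j}\quad(i\in I).$$
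For small $\tau$, the set $G$ lies close to $y^*$, and $|g_0|^2\asymp\tau^q$ on it. Its $dx\,d\vartheta$-measure is $\asymp L^{|I|-1}$. By \eqref{laplace}, $d\mu\asymp L^{1-|I|}dx\,d\vartheta$ on $G$, so $\mu(G)\gtrsim1$. By \eqref{rho} and \eqref{wedge},
$$\MA(\rho)\gtrsim L^{-(n-|I|-\nu)-2(|I|-1)}dx\,d\vartheta\asymp L^{-b}\,d\mu\qquad\text{on }G.$$
Hence \eqref{blocki} gives $\int_G|u|^nd\mu\lesssim L^b\Capa(\Sigma)$. By Lemma \ref{holder} and H\"older's inequality,
$$\mu(\varpi^{-1}\Sigma)\leq\int|u|^{np}d\mu\leq C_p\big(L^b\Capa(\Sigma)\big)^p.$$
In this chart $\varpi^*\lambda\lesssim\tau^cL^d\mu$, so its contribution to $|\Sigma|$ is bounded as required.

\emph{Case $I=\emptyset$.} Now $\int_Pe^{-\langle A,x\rangle}dx$ lies between $\tau^C$ and $C\tau^{c+\kappa}$. Let $G\subset P\times\mathbb T^n$ be defined by $x_j\leq C_1L$ for exceptional $j$, and $x_j\leq1$ for the other $j$. If $C_1$ is large, then $\mu(G)\gtrsim1$. The density of $\mu$ with respect to $dx\,d\vartheta$ is uniformly bounded, because $P+\R_+^n\subset P$. So \eqref{rho} gives $\MA(\rho)\gtrsim L^{-2n}d\mu$ on $G$. As in the first case, this chart contributes at most
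$$C_p\,\tau^{c+\kappa}\big(L^{2n}\Capa(\Sigma)\big)^p\leq C_p'\,\tau^c\Capa(\Sigma)^p.$$
Summing over the charts completes the proof.
\end{proof}

\begin{lemma}\label{solve}
There is $\tau_0>0$ with the following property. Let $\tau\leq\tau_0$ and $p>1$, and let $\Xi\geq0$ be continuous with compact support in $T_\tau$. Then there is a continuous psh function $v$ on $B$ such that
$$\MA(v)\geq\Xi\,\lambda,\qquad-\beta\leq v\leq\beta\log^+(e^\psi/\tau),$$
where $\beta^n=C_p\,L^b(\tau^cL^d)^{1-1/p}\|\Xi\|_{L^p}$.
\end{lemma}

\begin{proof}
By homogeneity we may assume that $L^b(\tau^cL^d)^{1-1/p}\|\Xi\|_{L^p}=1$. Since $T_{R\tau}$ is hyperconvex, there is a continuous psh function $v$ on it, vanishing on the boundary, with $\MA(v)=\Xi\lambda$ \cite{Bl2}. H\"older's inequality and Proposition \ref{cap}, with exponent $2p/(p-1)$, give
$$L^b\int_\Sigma\Xi\,d\lambda\lesssim\big(L^b\Capa(\Sigma)\big)^2$$
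for all Borel sets $\Sigma$.

Put $\alpha(t)=L^b\int_{\{v<-t\}}\Xi\,d\lambda$. By Lemma \ref{volume}, $\alpha(0)\lesssim1$. By the comparison principle (cf. \cite{Kolo}), for $t\geq0$ and $h>0$,
\begin{equation}\label{compare}
h^nL^b\Capa\{v<-t-h\}\leq\alpha(t).
\end{equation}
Hence $\alpha(t+h)\lesssim h^{-2n}\alpha(t)^2$. De Giorgi's iteration shows that $\alpha(\beta)=0$ for a constant $\beta$ independent of $\tau$ and $\Xi$. Then \eqref{compare} gives $v\geq-\beta$.

Replace $v$ by $\max\{v,\beta(\psi-\log R\tau)\}$ on $T_{R\tau}$, and extend it by $\beta(\psi-\log R\tau)$ to the rest of $B$. Since $R\geq3$, this does not change $v$ on $T_\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The ideal $\fa$ and the ideal of the $g_a$ can be far apart, so $T_\tau$ can be much smaller than $S_\tau$ as a set. We pass from one to the other by summing over scales.

\begin{proposition}\label{sub}
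There is a ball $B'\Subset B$ centred at $0$ such that, for every small $\tau$, there is a continuous psh function $v$ on $B'$ with
$$-C\leq v\leq L+C,\qquad\MA(v)\gtrsim\Lambda\,e^v\,(1+e^\varphi/\tau)^{-c-2}\,\lambda.$$
\end{proposition}

\begin{proof}
We have $1+e^\psi/\tau\leq e^{\psi-\varphi}(1+e^\varphi/\tau)$. Decomposing $B$ by the sets $S_{2^k\tau}$ and using Lemma \ref{volume}, we get
\begin{equation}\label{tail}
\begin{split}
\int_B(1+e^\psi/\tau)^\eta(1+e^\varphi/\tau)^{-c-2}d\lambda&\lesssim\sum_{k\geq0}2^{k(\eta-c-2)}(2^k\tau)^cL^d\\
&\lesssim\tau^cL^d.
\end{split}
\end{equation}
Choose $p>1$ and $\gamma\in(0,1)$ such that
$$\kappa:=\eta/p-\gamma-c(1-1/p)>0,$$
and put $\Xi=(1+e^\psi/\tau)^\gamma(1+e^\varphi/\tau)^{-c-2}$.

For each $k\geq0$ with $\tau_k=2^{k+2}\tau\leq\tau_0$, choose a continuous function $\Xi_k$ with $0\leq\Xi_k\leq\Xi$. We require that $\Xi_k=\Xi$ where $2^k\leq1+e^\psi/\tau\leq2^{k+1}$, and that $\Xi_k$ is supported where $2^{k-1}\leq1+e^\psi/\tau\leq3\cdot2^k$. Then $\Xi_k$ has compact support in $T_{\tau_k}$, and $\sum\Xi_k\geq\Xi$ on $T_{\tau_0/8}$. By \eqref{tail},
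$$\|\Xi_k\|_{L^p}\lesssim2^{k(\gamma-\eta/p)}(\tau^cL^d)^{1/p}.$$

Apply Lemma \ref{solve} to $\Lambda\Xi_k$ at the scale $\tau_k$. Since $|\log\tau_k|\leq L$, we obtain functions $v_k$ with constants $\beta_k$ satisfying
$$\beta_k^n\lesssim L^b\,(2^{kc}\tau^cL^d)^{1-1/p}\,\Lambda\,2^{k(\gamma-\eta/p)}(\tau^cL^d)^{1/p}=2^{-k\kappa}.$$
So $\sum\beta_k$ is bounded independently of $\tau$. Let $v=\varepsilon\sum v_k$, where $\varepsilon>0$ is fixed and $\varepsilon\sum\beta_k\leq\gamma$. Then
$$-C\leq v\leq\gamma\log(1+e^\psi/\tau),$$
and $\MA(v)\geq\varepsilon^n\Lambda\,\Xi\,\lambda$ on $T_{\tau_0/8}$. It remains to take $B'\Subset T_{\tau_0/8}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For small $\tau$ we have $S_\tau\subset B'$. For a large constant $C_1$, the function $v+\log\Lambda-C_1$ is a subsolution on $S_\tau$. Hence $V_{S_\tau}(0)\gtrsim\Lambda$ by Proposition \ref{basic}. Together with Proposition \ref{upper} and Lemma \ref{volume}, this proves i).

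For ii), let $z^0\in\Omega$ be close to $0$ with $|z^0|\lesssim\delta=\delta(z^0)$. Since $r$ is $C^1$,
$$r(z^0+z)=r(z^0)+r(z)+o(\delta)$$
as $z^0$ and $z$ tend to $0$. By (A), $z^0+S_{(\varepsilon\delta)^{1/s}}\subset\Omega$ for a small fixed $\varepsilon$. The upper bounds for $V_\Omega(z^0)$ and $K_\Omega(z^0)$ follow from i) by monotonicity.

For the lower bounds, use (A) to choose $\tau\asymp\delta^{1/s}$ with $z^0\in S_\tau$. By (B) and Proposition \ref{sub},
$$u=v+(c+2)\chi_\tau+\log\Lambda-C_1$$
is a subsolution on $\Omega\cap B'$ if $C_1$ is large. Near $\partial B'$ we have
$$u\leq L-(c+2)L+cL+C=C-L.$$
The function $u_0=|z|^2-\sup_\Omega|z|^2$ is a bounded subsolution on $\Omega$. So for small $\tau$, the function $\max\{u,u_0\}$, extended by $u_0$ outside $B'$, is a subsolution on $\Omega$. At $z^0$ it is at least $\log\Lambda-C$. Thus $V_\Omega(z^0)\gtrsim\Lambda$.

For the Bergman kernel, consider the psh function
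$$\phi=n\log\frac{|f-f(z^0)|^2}{\tau}+\log\Big(1+\frac{|f|^2}\tau\Big)+(n+2)\chi_\tau$$
on $\Omega\cap B$. It satisfies $\phi\leq C-\log(1+|f|^2/\tau)$ everywhere, and $\phi\geq-C_2$ where $4\tau\leq|f|^2<9\tau$. Replace $\phi$ by $\max\{\phi,-C_2-1\}$ where $|f|^2>8\tau$. For small $\tau$ it then extends by a constant to a psh function on $\Omega$, with $\phi\leq C$.

Let $\Theta$ be a fixed smooth function of $|f|^2/\tau$, equal to $1$ on $S_{5\tau}$ and to $0$ outside $S_{7\tau}$. Then $\ii\partial\Theta\wedge\bar\partial\Theta\lesssim\ddb\phi$. H\"ormander's estimate \cite{Hor} gives a solution of $\bar\partial U=\bar\partial\Theta$ on $\Omega$ with
$$\int_\Omega|U|^2e^{-\phi}d\lambda\lesssim|S_{7\tau}|.$$
Since $e^{-\phi}$ is not integrable near $z^0$, we have $U(z^0)=0$. So $\Theta-U$ is holomorphic, equals $1$ at $z^0$, and has squared norm $\lesssim\tau^cL^d$. Hence $K_\Omega(z^0)\gtrsim\tau^{-c}L^{-d}$.
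\end{proof}

\section{Proof of Theorem \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
In this section $\delta>0$ is a small parameter, $L=|\log\delta|$ and $p_\delta=(0,0,1-\delta)$. Let $e_1,e_2,e_3$ be the coordinate vectors. Theorem \ref{intro} applies at the boundary point $(0,0,1)$, with $f=(z_1z_2,z_1^3,z_2^3)$. This is the case $n=2$ of Example \ref{cone}, so
\begin{equation}\label{herbort}
V_\Omega(p_\delta)\asymp\delta^{-3}L^{-2},\qquad K_\Omega(p_\delta)\asymp\delta^{-3}L^{-1}.
\end{equation}

\emph{The K\"ahler-Einstein metric at $p_\delta$.} The rotations of $z_1$ and of $z_2$, and the exchange of $z_1$ and $z_2$, are isometries fixing $p_\delta$. So the metric there is diagonal, with entries $\gamma,\gamma,\gamma_3$, and $\gamma^2\gamma_3=V_\Omega(p_\delta)$. Yau's Schwarz lemma \cite{Yau}, applied to the map $w$ into the unit disc, gives $\gamma_3\gtrsim\delta^{-2}$.

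The function $U(t)=\log V_\Omega(0,0,e^{-t})$ is convex, with $U''=4e^{-2t}\gamma_3$. By \eqref{herbort}, its oscillation on $[t/2,4t]$ is bounded as $t\to0$. Hence $\int_t^{2t}U''\lesssim1/t$, and $\gamma_3\lesssim\delta^{-2}$ along a sequence $\delta\to0$. We conclude that
\begin{equation}\label{gamma}
\gamma\lesssim\delta^{-1/2}L^{-1}\ \text{ for all small }\delta,\qquad\gamma\asymp\delta^{-1/2}L^{-1}\ \text{ along a sequence}.
\end{equation}

\emph{The Kobayashi metric.} The disc $\zeta\mapsto(\delta^{1/6}\zeta,0,1-\delta)$ shows that $\Ko(e_1)\leq\delta^{-1/3}$ at $p_\delta$. By \eqref{gamma}, the ratio $\KE/\Ko$ is unbounded.

The function $z_1z_2(1-w^2)^{-1/2}$ is holomorphic on $\Omega$, and its modulus is less than $1$. Compose it with a holomorphic disc through $p_\delta$ whose derivative at the origin is $\alpha(e_1+e_2)$. Cauchy's estimate for the second Taylor coefficient gives $|\alpha|^2\leq(2\delta)^{1/2}$. So
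$$\Ko(e_1+e_2)\geq(2\delta)^{-1/2},\qquad\text{while}\qquad\KE(e_1+e_2)=2\gamma.$$
By \eqref{gamma}, the ratio $\Ko/\KE$ is unbounded.

\emph{The Bergman metric.} Recall that, for a tangent vector $\mathbf v$ at a point $p$,
\begin{equation}\label{extremal}
\Be(\mathbf v)=K_\Omega(p)^{-1}\sup\{|d\Phi(\mathbf v)|^2:\Phi(p)=0,\ \|\Phi\|_{L^2(\Omega)}\leq1\},
\end{equation}
where $\Phi$ is holomorphic. Define $a$ and $\varepsilon$ by $a^6=\varepsilon^2=\delta/8$. Then $\Omega$ contains
$$D=D'\times\{|w-1+\delta|<\delta/2\},\qquad D'=\{|z_1|<a,\ |z_2|<a,\ |z_1z_2|<\varepsilon\}.$$
The monomials form an orthogonal basis of the Bergman space of $D'$. Integrating over $\varepsilon/a<|z_1|<a$ and $|z_2|<\varepsilon/|z_1|$, we find
\begin{equation}\label{norms}
\|1\|^2_{L^2(D')}\gtrsim\delta L,\qquad\|z_1^j\|^2_{L^2(D')}\gtrsim\delta a^{2j}/j\quad(j\geq1).
\end{equation}
Therefore $|\partial_{z_1}\Phi(p_\delta)|^2\lesssim\delta^{-3}a^{-2}\|\Phi\|^2$. By \eqref{herbort} and \eqref{extremal}, $\Be(e_1)\lesssim\delta^{-1/3}L$ at $p_\delta$. Comparing with \eqref{gamma}, we see that $\KE/\Be$ is unbounded.

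For the last ratio, we move to the point $p'_\delta=(a',0,1-\delta)$, where $a'=aL^{-1/2}$. By \eqref{norms},
\begin{equation}\label{kprime}
K_\Omega(p'_\delta)\leq K_D(p'_\delta)\lesssim\delta^{-3}\Big(L^{-1}+\sum_{j\geq1}jL^{-j}\Big)\lesssim\delta^{-3}L^{-1}.
\end{equation}
Put $h=2\delta/(1+\delta-w)$, so that $h(p'_\delta)=1$, and define
$$\Phi_1=\Big(\frac{z_1}{a'}-1\Big)h^4,\qquad\Phi_2=\frac{z_1z_2}{\varepsilon}\,h^4,\qquad\Phi_3=\frac{w-1+\delta}{\delta}\,h^4.$$
These functions vanish at $p'_\delta$.

Let $t=2^k\delta$ with $k\geq0$. On the part of $\Omega$ where $t\leq|1+\delta-w|<2t$, we have $|h|\asymp\delta/t$ and $|f|^2<4t$, and $w$ ranges over a set of area $\lesssim t^2$. Also,
$$|\{|f|^2<4t\}|\lesssim tL,\qquad\int_{\{|f|^2<4t\}}|z_1|^2d\lambda\lesssim t^{4/3}.$$
Summing over $k$ gives $\|\Phi_j\|^2\lesssim\delta^3L$ for $j=1,2,3$. By \eqref{extremal} and \eqref{kprime}, at $p'_\delta$,
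$$\Be\gtrsim\sum_j|d\Phi_j|^2=\frac{|dz_1|^2}{a'^2}+\frac{a'^2|dz_2|^2}{\varepsilon^2}+\frac{|dw|^2}{\delta^2}.$$
So the determinant of the Bergman metric at $p'_\delta$ is $\gtrsim\delta^{-3}$.

On the other hand, consider the map
$$(\xi,\zeta,w)\longmapsto\big(a'e^{\xi},\ \zeta e^{-\xi}/a',\ w\big)$$
on the polydisc $|\xi|<\frac12\log L$, $|\zeta|<\varepsilon$, $|w-1+\delta|<\delta/2$. It has Jacobian $1$, takes values in $D$ for small $\delta$, and sends the centre to $p'_\delta$. By Proposition \ref{basic},
$$V_\Omega(p'_\delta)\lesssim\delta^{-3}(\log L)^{-2}.$$
The ratio of the determinants of the Bergman and K\"ahler-Einstein metrics at $p'_\delta$ therefore tends to infinity. Hence $\Be/\KE$ is unbounded.
\end{proof}

\end{document}
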